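\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
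\newcommand{\N}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}

\begin{document}

\title[Quartic twists of traces of modular functions]{Quartic twists of traces of modular functions\\ and Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we extend the modularity of traces of singular moduli and of cycle integrals from genus characters to class group characters of order four. The generating series are Hilbert modular forms of half-integral weight over a real quadratic field. As a special case, the twisted traces of singular moduli are the coefficients of a meromorphic form of weight $(1/2,3/2)$ with poles on Hirzebruch--Zagier curves, and the twisted cycle integrals of the $j$-invariant are the holomorphic coefficients of a harmonic form of weight $(1/2,1/2)$. We also obtain quartic analogs of the Shintani and Katok--Sarnak lifts. The results hold for all congruence subgroups, and every character of order four of the narrow class group of a quadratic field occurs. The proofs rest on a reciprocity symbol on a quadratic cone in five variables which is its own partial Fourier transform.
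\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\it Generating series of twisted traces}.
For a non-square discriminant $\Delta$, let $\calQ_\Delta$ be the set of integral binary quadratic forms $Q=[a,b,c]$ with $b^2-4ac=\Delta$. A form determines a CM point $z_Q$ in the upper half plane $\h$ if $\Delta<0$, and a closed geodesic $C_Q$ on the modular curve if $\Delta>0$. Zagier \cite{Za2} proved that the sums of the singular moduli $j(z_Q)$ over the classes of discriminant $\Delta$ are the coefficients of a modular form of weight $3/2$. Duke, Imamoglu and T\'oth \cite{DIT1} found a harmonic form of weight $1/2$ whose holomorphic coefficients are the corresponding sums of cycle integrals of $j$. Bruinier and Funke \cite{BF} and Bruinier, Funke and Imamoglu \cite{BFI} obtained both generating series as theta lifts, for all congruence subgroups. For cusp forms in place of $j$, results of this kind go back to Shintani \cite{Shin}, Kohnen \cite{Ko}, and Katok and Sarnak \cite{KS}.

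To recover the individual values one has to twist the sums by the characters of the class group. Modularity persists for the genus character attached to a factorization $\Delta=d_1d_2$, see \cite{Ko,Za2,DIT1,DIT2,AE}. For instance, the twisted traces of singular moduli are coefficients of weight $1/2$ in $d_1$ and of weight $3/2$ in $d_2$, and Zagier assembles them into a meromorphic function of two variables. However, genus characters are precisely the characters of order at most two. To our knowledge, no such theorem for the values or the cycle integrals of $j$ is available for characters of higher order.

In this paper, we prove one for the characters of order four. The pair $(d_1,d_2)$ is replaced by a pair of conjugate integers $(\delta,\delta')$ in a real quadratic field, and the generating series become Hilbert modular forms.

\medskip

\noindent{\it Singular moduli and characters of order four}.
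Let $F\subset\R$ be a real quadratic field with discriminant $D$, ring of integers $\OO$, norm $\N$ and trace $\Tr$. For $\delta\in\OO$ we put
\[
\Delta=\Delta(\delta)=D\N(\delta).
\]
The field $F(\sqrt\delta,\sqrt{\delta'})$ is cyclic of degree dividing four over $\Q(\sqrt\Delta)$, and it defines a ring class character $\chi_\delta$. This is the classical construction of R\'edei and Reichardt \cite{RR}. Every character of order four of the narrow class group of a quadratic field arises from some $F$ and $\delta$ (Proposition~\ref{prop:all}). For the split algebra $F=\Q\times\Q$ the same recipe gives the genus characters.

Let $\calD$ be the set of non-zero $\delta\in\OO$ which are squares modulo $4$ and for which the conductor of the discriminant $\Delta$ is prime to $2D$. For $\delta\in\calD$ we define in Section~\ref{sec:char} a class function $\chi_\delta(Q)$ on $\calQ_\Delta$. If $\Delta$ is fundamental, it is just the character $\chi_\delta$. With $\G(1)=\PSL_2(\Z)$ and the hyperbolic line element $d\ell$, we set
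\[
\tr_\delta(f)=\sum_{Q\in\G(1)\bs\calQ_\Delta}\chi_\delta(Q)\cdot
\begin{cases}
\frac{1}{2|\G(1)_Q|}f(z_Q)&\text{if $\N(\delta)<0$,}\\[1ex]
\frac1{2\sqrt\pi}\int_{C_Q}f\,d\ell&\text{if $\delta\gg0$.}
\end{cases}
\]
In the first case both positive and negative definite forms are counted. We take $f\in\C[j]$ with regularized average value zero, for example $f=j-720$.

\begin{theorem}\label{th:intro1}
The series
\[
\Phi(\tau,f)=\sum_{\substack{\delta\in\calD\\ \delta>0>\delta'}}\frac{\tr_\delta(f)}{\sqrt\delta}\;e\Big(\frac{\delta\tau_1-\delta'\tau_2}{\sqrt D}\Big)
\]
converges when $\Im(\tau_1)\Im(\tau_2)$ is large. It continues to a meromorphic Hilbert modular form of weight $(1/2,3/2)$ for a congruence subgroup of $\SL_2(\OO)$, whose poles are simple and lie on Hirzebruch--Zagier curves.
\end{theorem}

Here $e(x)=e^{2\pi ix}$. For example, let $F=\Q(\sqrt5)$ and $\delta=3+2\sqrt5$. Then $\Delta=-55$, the class group is cyclic of order four, and the coefficient of index $\delta$ for $f=j-720$ is
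\[
\frac1{\sqrt{3+2\sqrt5}}\left(j\Big(\frac{1+\sqrt{-55}}2\Big)-j\Big(\frac{3+\sqrt{-55}}8\Big)\right)\in F.
\]

\medskip

\noindent{\it Cycle integrals}.
We obtain Theorem~\ref{th:intro1} by differentiating a series which contains the real and the imaginary quadratic traces together. Write $\tau_j=u_j+iv_j$. Put $\beta(y)=1$ for $y>0$ and $\beta(y)=\sqrt\pi\erfc(2\sqrt{\pi|y|})$ for $y<0$.

\begin{theorem}\label{th:intro2}
The series
\[
H(\tau,f)=\sum_{\substack{\delta\in\calD\\ \text{$\delta>0$ or $\delta'>0$}}}\frac{\tr_\delta(f)}{\sqrt{|\N(\delta)|}}\,\beta(\delta v_1)\beta(\delta'v_2)\,e(\delta\tau_1+\delta'\tau_2)
\]
converges when $v_1v_2$ is large. It continues to a Hilbert modular form of weight $(1/2,1/2)$ for a congruence subgroup, which is harmonic in each variable and has logarithmic singularities along curves.
\end{theorem}

Thus the twisted cycle integrals of $j$ form the holomorphic part of $H$. This is the quartic counterpart of the main generating series of \cite{DIT1} and \cite{BFI}. In Section~\ref{sec:main} we state it for harmonic weak Maass forms on an arbitrary congruence subgroup.

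\medskip

\noindent{\it Cusp forms}.
The same construction gives liftings from cusp forms over $\Q$ to Hilbert modular forms of half-integral weight. For Maass cusp forms this is part of Theorem~\ref{th:main}. For holomorphic forms of level one it reads as follows.

\begin{theorem}\label{th:intro3}
Let $f$ be a cusp form of weight $2k$ for $\G(1)$. Then
\[
\sum_{\substack{\delta\in\calD\\ \delta\gg0}}\bigg(\sum_{Q\in\G(1)\bs\calQ_\Delta}\chi_\delta(Q)\int_{C_Q}f(z)Q(z,1)^{k-1}dz\bigg)e(\delta\tau_1+\delta'\tau_2)
\]
is a holomorphic Hilbert modular form of parallel weight $k+1/2$ for a congruence subgroup.
\end{theorem}

For eigenforms, the size of these coefficients is explained by $L$-functions. The character $\chi_\delta$ and the quadratic character of $F(\sqrt\delta)/F$ induce the same Galois representation over $\Q$. Hence Waldspurger's formula \cite{Wa} relates the squared absolute value of a twisted trace to a central value of a quadratic twist of the base change of $f$ to $F$. The same central values govern the coefficients of Hilbert modular forms of half-integral weight \cite{BM,ST}. Such a comparison does not see the signs of the traces, on which modularity depends, and it is not available for $j$.

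\medskip

\noindent{\it The cone and its Fourier transform}.
We regard a pair $(\delta,Q)$ as a point on the cone
\[
b^2-D\N(\delta)=4ac,
\]
and we factor $\chi_\delta(Q)$ into local symbols. Two groups act on this cone. The group $\SL_2(\Q)$ acts on $(a,b,c)$ and fixes $\delta$, while $\SL_2(F)$ acts on $(a,\delta,c)$ and fixes $b$. Artin reciprocity shows that the symbol is invariant under $\SL_2(\Z)$, and also that it produces a multiplier of half-integral weight under the second action.

The two actions are linked by the Fourier transform in $(b,\delta)$ for fixed $a$. We show that it fixes the local symbol at every prime not dividing $2D$, and that it preserves the shape of the symbol at the remaining primes. It follows that the generating series of the traces of a Poincar\'e series on $\h$ is a Poincar\'e series on $\h^2$, summed over a hyperboloid $b=m$.

Comparing two families of Poincar\'e series through an identity of exponential sums is the method of Zagier \cite{Za1} and Kohnen \cite{Ko}, see also \cite{Ja,DIT1,DIT2}. Our Fourier transform generalizes the one for genus characters in \cite{GKZ,BO,AE}. We expect the underlying kernel to belong to the minimal representation of a double cover of a form of $\operatorname{SO}(7)$. Liftings of that type were studied for split groups by Bump, Friedberg and Ginzburg \cite{BFG}. We make no use of representation theory.

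Our results have limits. We do not determine the level of the Hilbert modular forms, and we restrict the index $\delta$ at the primes dividing $2D$. The method does not apply to characters of order three or of order larger than four.

\section{Hilbert modular forms and quartic characters}\label{sec:char}

\subsection{Forms of half-integral weight}

We embed $F$ in $\R^2$ by $x\mapsto(x,x')$, so that $\SL_2(F)$ acts on $\h^2$. All powers are principal branches. Let $\theta(\tau)=\sum_{x\in\OO}e(x^2\tau_1+x'^2\tau_2)$. For $k_1,k_2\in\frac12+\Z$, we say that a function $P$ has {\it weight} $(k_1,k_2)$ if $P/\theta$ transforms with the integral weight $(k_1-\frac12,k_2-\frac12)$ under some congruence subgroup of $\SL_2(\OO)$. For $x_0\in F$, the quotient $\theta(\tau+x_0)/\theta(\tau)$ is invariant under a congruence subgroup, see \cite{Sh}. Hence the notion of weight is preserved by $\tau\mapsto\tau+x_0$.

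\begin{lemma}\label{lem:gen}
A function $P$ has weight $(k_1,k_2)$ if and only if there is an integer $M\geq1$ such that for all $x\in M\OO$ we have
\begin{equation}\label{eq:gen}
P(\tau+x)=P(\tau),\qquad P\Big(\frac{\tau}{x\tau+1}\Big)=(x\tau_1+1)^{k_1}(x'\tau_2+1)^{k_2}P(\tau).
\end{equation}
\end{lemma}

\begin{proof}
By Poisson summation, $\theta(\tau)$ is $(i/\tau_1)^{1/2}(i/\tau_2)^{1/2}$ times a periodic function of $-1/\tau$. So $\theta$ satisfies \eqref{eq:gen} with $k_1=k_2=1/2$ for some $M$. By a theorem of Vaserstein \cite{Va} (see also \cite{Li}), the group generated by the upper and lower unipotent matrices with off-diagonal entry in $M\OO$ contains a principal congruence subgroup of $\SL_2(\OO)$. We apply this to $P/\theta$.
\end{proof}

\subsection{The character $\chi_\delta$}

Let $k$ be $\Q$ or a completion $\Q_v$. Let $\delta\in(F\otimes k)^\times$, put $\Delta=D\N(\delta)$, and let $K$ be the quadratic \'etale algebra $k[\sqrt\Delta]$. We choose $k$-algebra maps from $F\otimes k$ and $K$ to $\bar k$, and elements $\alpha_1,\alpha_2\in\bar k$ with
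\[
\alpha_1^2=\delta,\qquad\alpha_2^2=\delta',\qquad\sqrt D\,\alpha_1\alpha_2=\sqrt\Delta.
\]
For $g\in\operatorname{Gal}(\bar k/k(\sqrt\Delta))$ we put
\begin{equation}\label{eq:chi}
\chi_\delta(g)=\begin{cases}g(\alpha_1)/\alpha_1&\text{if $g\sqrt D=\sqrt D$,}\\ i\cdot g(\alpha_1)/\alpha_2&\text{if $g\sqrt D=-\sqrt D$.}\end{cases}
\end{equation}
Here the quotients are $\pm1$, and $i\in\C$. In other words, $\operatorname{Gal}(\bar k/k)$ acts on a square with vertices labeled $\pm\alpha_1,\pm\alpha_2$, the stabilizer of $\sqrt\Delta$ acts by rotations, and $\chi_\delta$ is the angle of rotation. The character does not depend on the $\alpha_j$ or on the map chosen for $F\otimes k$. It is inverted if $\sqrt\Delta$ is replaced by $-\sqrt\Delta$.

By class field theory, with uniformizers corresponding to arithmetic Frobenius elements, we view $\chi_\delta$ as a character of $K^\times$ if $k=\Q_v$, and of the idele class group of $K$ if $k=\Q$. If $K=k\times k$, we use \eqref{eq:chi} on each factor. Since reflections have order two and invert rotations, $\chi_\delta$ is trivial on the image of the transfer, that is, on $\Q_v^\times$. Let $(\,,\,)_v$ be the Hilbert symbol. From \eqref{eq:chi} we see for $y\in K^\times$ that
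\begin{equation}\label{eq:twist}
\chi_{tu^2\delta}(y)=(t,\N_{K/\Q_v}y)_v\,\chi_\delta(y)\qquad(t\in\Q_v^\times,\ u\in(F\otimes\Q_v)^\times),
\end{equation}
where we take $t\N(u)\sqrt\Delta$ as the square root of $\Delta(tu^2\delta)$. If $v$ splits in $F$ and $\delta_j$ is either component of $\delta$, then
\begin{equation}\label{eq:split}
\chi_\delta(y)=(\delta_j,\N_{K/\Q_v}y)_v.
\end{equation}

\subsection{A reciprocity symbol}

Let $W=\Q\oplus F$ with the quadratic form
\[
q(w)=b^2-D\N(\delta),\qquad w=(b,\delta),
\]
of signature $(2,1)$, and let $B(w,\tilde w)=q(w+\tilde w)-q(w)-q(\tilde w)$. We write $W_p=\Z_p\oplus\OO_p$. For $w\in W(\Q_v)$ with $q(w)\ne0$ we define
\[
r_v(w)=\chi_\delta(\sqrt\Delta-b)
\]
if $\N(\delta)\ne0$, and $r_v(w)=1$ otherwise. Artin reciprocity gives
\begin{equation}\label{eq:rec}
\prod_vr_v(w)=1\qquad(w\in W(\Q)).
\end{equation}
We have $r_v(-b,\delta)=\overline{r_v(b,\delta)}$, and $r_v(tw)=(t,q(w))_v\,r_v(w)$ by \eqref{eq:twist}. By \eqref{eq:split}, we have $r_\infty(w)=-1$ if $\delta\ll0$ and $q(w)<0$, and $r_\infty(w)=1$ otherwise.

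The function $r_p$ is locally constant where $b\,q(w)\ne0$. For $\N(\delta)\neq0$ this follows from \eqref{eq:twist}. Near $\N(\delta)=0$ it holds because $1-\sqrt\Delta/b$ is a fourth power in $K$.

Now suppose that $b\ne0$ and that $q(w)/b^2$ is close to $0$ in $\Q_p$. Then $\Delta$ has a square root in $\Q_p$ which is close to $b$. With this root, \eqref{eq:chi} defines a character $\kappa_w$ of $\Q_p^\times$. It is locally constant in $w$, and
\begin{equation}\label{eq:kappa}
\kappa_{tw}=(t,\cdot)_p\,\kappa_w,\qquad r_p(w)=\kappa_w\Big(\frac{b-\sqrt\Delta}{b+\sqrt\Delta}\Big)=\kappa_w\Big(\frac{q(w)}{4b^2}\Big),
\end{equation}
the latter for $q(w)\ne0$.

Let $p\nmid2D$, and let $w\in W_p$ be primitive with $p\mid q(w)$. If $p$ splits in $F$, then $\delta$ is a unit at some $\mathfrak p\mid p$, and we put $\sigma_p(w)=\leg{\delta}{\mathfrak p}$. This does not depend on the choice of $\mathfrak p$. If $p$ is inert, then $b$ and $\delta$ are units, and we put $\sigma_p(w)=\pm i$ according as $\delta^{(p+1)/2}\equiv\pm b/\sqrt D\pmod p$.

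\begin{lemma}\label{lem:sigma}
If $p\nmid2D$ and $w\in W_p$ is primitive with $q(w)\ne0$, then $r_p(w)=\sigma_p(w)^{\ord_pq(w)}$. Here a zeroth power means $1$.
\end{lemma}

\begin{proof}
If $\delta\in p\OO_p$, then $b$ and $q(w)$ are units and $1-\sqrt\Delta/b$ is a fourth power, so $r_p(w)=1$. Assume that $\delta\notin p\OO_p$. For split $p$ the claim follows from \eqref{eq:split}. For inert $p$ the character $\chi_\delta$ is unramified. If $q(w)$ is a unit, so is $\sqrt\Delta-b$. Otherwise $K$ is split. Then $\sqrt\Delta-b$ has valuation $\ord_pq(w)$ in the factor where $\sqrt\Delta\equiv b$, and is a unit in the other. In the first factor, the Frobenius $g$ satisfies $g(\alpha_1)/\alpha_2\equiv\alpha_1^p/\alpha_2\equiv\delta^{(p+1)/2}\sqrt D/b$.
\end{proof}

\subsection{The function $\chi_\delta(Q)$}

Let $\calC$ be the cone of all $X=(a,w,c)$ with $q(w)=4ac$, and write $X^*=(c,w,a)$. A point of $\calC$ is the same as a pair $(\delta,Q)$, where $Q=[a,b,c]$ has discriminant $D\N(\delta)$. We fix a finite set $\Sigma$ of primes containing those which divide $2D$. For $X\in\calC(\Q_v)$ with $a\ne0$ we define $\chi_v(X)$ as follows.

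If $p\notin\Sigma$ and $X$ is integral and primitive, we put
\[
\chi_p(X)=\begin{cases}1&\text{if $a$ is a unit,}\\ \sigma_p(w)^{\ord_pa}&\text{if $w$ is primitive,}\\ r_p(w)&\text{if $c$ is a unit.}\end{cases}
\]
The cases are consistent by Lemma~\ref{lem:sigma}. For such $X$ and $n\geq0$ we put $\chi_p(p^{2n}X)=\leg Dp^np^n\chi_p(X)$. At all other points we put $\chi_p=0$.

If $p\in\Sigma$, we define $\chi_p(X)$ only when $\N(\delta)\ne0$ and $\chi_\delta$ is unramified. It is the value of $\chi_\delta$ on the fractional ideal of the maximal order of $K$ generated by $a$ and $\omega=(\sqrt\Delta-b)/2$.

Finally, $\chi_\infty(X)=-1$ if $a<0$ and $\delta\ll0$, and $\chi_\infty(X)=1$ otherwise.

At every place we have
\begin{equation}\label{eq:swap}
\chi_v(X)=r_v(w)\,\overline{\chi_v(X^*)}\qquad(ac\ne0).
\end{equation}
For $p\in\Sigma$ this follows from the identity of ideals $(a,\omega)(c,\omega)=\omega\cdot(a,b,c)$. At the other places it is immediate from the definitions and Lemma~\ref{lem:sigma}.

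\begin{proposition}\label{prop:class}
Let $\delta\in\OO$ be non-zero, and assume that $\chi_\delta$ is unramified at the primes in $\Sigma$. Then $\Delta$ is not a square in $\Q_p$ for any $p\mid D$. The function
\[
\chi_\delta(Q)=\prod_v\chi_v(\delta,Q)
\]
on $\calQ_\Delta$ is invariant under $\G(1)$. If $a>0$ is prime to $\Delta$ and to $\Sigma$, it is the value of $\chi_\delta$ on the ideal $(a,\omega)$.
\end{proposition}

\begin{proof}
If $\Delta$ were a square in $\Q_p$, the inertia group of $\Q_p$ would lie in the kernel of \eqref{eq:chi}. It would then fix $\sqrt D$, which is impossible for $p\mid D$. In particular, $ac\neq0$ on $\calQ_\Delta$.

Replacing $b$ by $-b$ conjugates each $\chi_v$. So \eqref{eq:rec} and \eqref{eq:swap} give the invariance under $[a,b,c]\mapsto[c,-b,a]$. Each $\chi_v$ is invariant under $b\mapsto b+2a$. For $p\notin\Sigma$ this is part of the local Proposition~\ref{prop:good} below, and for the other places it is clear. The last assertion follows from the computation of the Frobenius in Lemma~\ref{lem:sigma} and from \eqref{eq:split}.
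\end{proof}

\section{Cycles and traces}\label{sec:traces}

In this section, we define the twisted traces for a congruence subgroup $\G\subset\G(1)$. We write $\Z_\Sigma=\prod_{p\in\Sigma}\Z_p$, and similarly $\OO_\Sigma$ and $F_\Sigma$.

\subsection{Weight functions}

\begin{definition}
A {\it weight function} for $\G$ is a locally constant function $h(\delta,Q)$ on $\OO_\Sigma\times\Z_\Sigma^3$ which is $\G$-invariant in $Q$, and on whose support $\delta\in F_\Sigma^\times$ and $\chi_\delta$ is unramified at all $p\in\Sigma$.
\end{definition}

\begin{example}\label{ex:std}
Let $\Sigma$ be the set of primes dividing $2D$. Then the characteristic function of the set $\calD$ of the introduction is a weight function for $\G(1)$. Indeed, $\calD$ is defined by congruences at $\Sigma$ which bound $\ord_p\N(\delta)$. The action on the square is induced both from $\chi_\delta$ and from the character of $F(\sqrt\delta)/F$. The conductor of the latter divides $\delta$, since $\delta$ is a square modulo $4$. Let $d_K$ be the discriminant of $K$ and $\mathfrak f$ the conductor of $\chi_\delta$. Comparing Artin conductors, we find that $d_K\N_{K/\Q}(\mathfrak f)$ divides $\Delta$. So $\chi_\delta$ is unramified outside the conductor of $\Delta$.
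\end{example}

\subsection{Traces}

For $\Delta<0$, the set $\calQ_\Delta$ contains the positive and the negative definite forms, and $z_Q\in\h$ is the root of $Q(z,1)$. For $\Delta>0$, let $c_Q$ be the geodesic $a|z|^2+b\Re(z)+c=0$, oriented so that $dz/Q(z,1)>0$. Let $C_Q=\G_Q\bs c_Q$. We write $\partial_Q$ for the derivative along the hyperbolic unit normal of $c_Q$ which points to the side $a|z|^2+b\Re(z)+c>0$.

Fix a weight function $h$. For a smooth function $f$ on $\G\bs\h$ and $\delta\in\OO$, we define
\begin{equation}\label{eq:trace}
\tr_\delta(f)=\sum_{Q\in\G\bs\calQ_\Delta}h(\delta,Q)\chi_\delta(Q)\cdot
\begin{cases}
\frac1{2|\G_Q|}f(z_Q)&\text{if $\N(\delta)<0$,}\\[1ex]
\frac1{2\sqrt\pi}\int_{C_Q}f\,d\ell&\text{if $\delta\gg0$,}\\[1ex]
\frac1{4\sqrt\pi}\int_{C_Q}\partial_Qf\,d\ell&\text{if $\delta\ll0$.}
\end{cases}
\end{equation}
Terms with $h(\delta,Q)=0$ are omitted. By Proposition~\ref{prop:class}, all geodesics that occur are closed. If $f$ is holomorphic, then $\partial_Qf\,d\ell=\pm i\,df$ along $C_Q$, so that $\tr_\delta(f)=0$ for $\delta\ll0$. For $\N(\delta)<0$ and for $\delta\gg0$ we have $\chi_\delta(-Q)=\overline{\chi_\delta(Q)}$. Hence in the situation of Example~\ref{ex:std} the CM trace is the sum over positive definite classes weighted by $\Re\chi_\delta$.

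\begin{proposition}\label{prop:all}
Let $\chi$ be a character of order four of the narrow class group of a quadratic field $K$ of discriminant $d_K$. Then there are $F$, $\delta$ and a weight function for $\G(1)$ for which \eqref{eq:trace} is the sum over $\G(1)\bs\calQ_{d_K}$ twisted by $\chi$.
\end{proposition}

\begin{proof}
The class field of $\chi$ is dihedral of degree $8$ over $\Q$. Complex conjugation lies in one of the two Klein four-subgroups of its Galois group. The fixed field $F$ of that subgroup is real quadratic. Let $F(\sqrt\delta)$ be a non-normal quartic subfield. The class field is cyclic over $\Q(\sqrt{D\N(\delta)})$, so this field is $K$, and $\chi_\delta=\chi^{\pm1}$. Replacing $\delta$ by $\delta'$ inverts $\chi_\delta$. After multiplying by a square, we may therefore assume that $\chi_\delta=\chi$, that $\delta\in\OO$, and that $D\N(\delta)=t^2d_K$ with an integer $t\geq1$.

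Let $\Sigma$ consist of the primes dividing $2Dt$. We take for $h$ the characteristic function of $U\times t\Z_\Sigma^3$, where $U$ is a small compact open neighborhood of $\delta$. The claim follows from Proposition~\ref{prop:class} and the definition of $\chi_p$, because $\chi$ is trivial on rational ideals.
\end{proof}

\section{The main result}\label{sec:main}

We can now state our results in general. They will be proved in Sections~\ref{sec:FT}--\ref{sec:Fourier}.

As in \cite{BFI}, let $H_0^+(\G)$ be the space of harmonic functions on $\G\bs\h$ which at each cusp are the sum of a bounded function and a polynomial in the inverse of the local parameter. It contains the weakly holomorphic modular functions. We say that $f\in H_0^+(\G)$ has {\it average zero} if its integral over $\G\bs\h$, truncated at height $T$ in each cusp, tends to $0$ as $T\to\infty$. This can always be arranged by adding a constant. With the Whittaker function $W_{\mu,\nu}$ we put
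\[
\calW_s(y)=|4\pi y|^{-1/4}\,W_{\frac14\sgn y,\,\frac s2-\frac14}(4\pi|y|).
\]
Then $\calW_s(\delta v)e(\delta u)$ is an eigenfunction of the Laplacian of weight $1/2$ with eigenvalue $s(1-s)/4$. Moreover, $\calW_1(y)=\beta(y)e^{-2\pi y}$.

\begin{theorem}\label{th:main}
Let $F$ be a real quadratic field, $\G$ a congruence subgroup, and $h$ a weight function for $\G$. For an eigenfunction $f$ of the Laplacian on $\G\bs\h$ with eigenvalue $s(1-s)$, put
\[
H(\tau,f)=\sum_{0\ne\delta\in\OO}\frac{\tr_\delta(f)}{\sqrt{|\N(\delta)|}}\,\calW_s(\delta v_1)\calW_s(\delta'v_2)\,e(\delta u_1+\delta'u_2).
\]
\begin{itemize}
\item[(i)] If $f$ is a Maass cusp form, then $H(\tau,f)$ converges on $\h^2$ and has weight $(1/2,1/2)$.
\item[(ii)] If $f\in H_0^+(\G)$ has average zero, then $H(\tau,f)$ converges when $v_1v_2$ is large. It extends to a real analytic function of weight $(1/2,1/2)$ on the complement of a locally finite union of curves
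\[
a_0\tau_1\bar\tau_2+\nu\tau_1+\nu'\bar\tau_2+c_0=0\qquad(a_0,c_0\in\Q,\ \nu\in F).
\]
Its singularities along these curves are at most logarithmic.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:mero}
If $f$ is weakly holomorphic with average zero, then
\[
\Phi(\tau,f)=\sum_{\delta>0>\delta'}\frac{\tr_\delta(f)}{\sqrt\delta}\,e\Big(\frac{\delta\tau_1-\delta'\tau_2}{\sqrt D}\Big)
\]
converges when $v_1v_2$ is large and continues to a meromorphic function on $\h^2$ of weight $(1/2,3/2)$. Its poles are simple and lie on Hirzebruch--Zagier curves.
\end{corollary}

\begin{theorem}\label{th:shintani}
Let $k\geq2$, and let $f$ be a holomorphic cusp form of weight $2k$ for $\G$. Then
\[
\sum_{\delta\gg0}\bigg(\sum_{Q\in\G\bs\calQ_\Delta}h(\delta,Q)\chi_\delta(Q)\int_{C_Q}f(z)Q(z,1)^{k-1}dz\bigg)e(\delta\tau_1+\delta'\tau_2)
\]
is holomorphic on $\h^2$ and has weight $(k+\frac12,k+\frac12)$.
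\end{theorem}

The theorems of the introduction are the case of Example~\ref{ex:std}.

\begin{remark}
In that example, take $f=j-720$. The principal form contributes about $e^{\pi\sqrt{|\Delta|}}$ in absolute value to $\tr_\delta(f)$ and dominates as $\Delta\to-\infty$. Since $\calD$ contains all $\delta\equiv1\pmod{8D}$, the form $\Phi(\tau,f)$ is non-zero for every $F$.

For fundamental $\Delta$ its coefficient lies in $F$. Indeed, let $y$ be the trace of the principal singular modulus from the Hilbert class field to $F(\sqrt\delta,\sqrt{\delta'})$. It is real, so $y=y_0+y_1\sqrt\delta$ with $y_0,y_1\in F$. Then $\tr_\delta(f)=2y_1\sqrt\delta$.
\end{remark}

\section{A Fourier transform on the cone}\label{sec:FT}

In this section, we compute the Fourier transform of the local symbols in the variable $w$. This is the arithmetic core of the paper.

Let $\psi=\prod\psi_v$ be the character of $\A/\Q$ with $\psi_\infty(x)=e(x)$. For $a\in\Q_p^\times$ and a Schwartz function $\varphi$ on $W(\Q_p)$, we put
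\[
\hat\varphi(\tilde w)=\int\varphi(w)\,\psi_p\Big(\frac{B(w,\tilde w)}{4a}\Big)d_aw,\qquad\calF_a\varphi=\gamma_p(q/4a)\,\hat\varphi.
\]
Here $d_aw$ is the self-dual measure, which is $|a|_p^{-3/2}$ times a fixed Haar measure, and $\gamma_p$ is the Weil index.

We recall from \cite{We} that the distribution $g=\psi_p(q/4a)$ satisfies $\hat g=\gamma_p(q/4a)g^{-1}$. The index is a character of the Witt group, and its product over all places is $1$ for a rational form. For the unary forms $tz^2$ it satisfies $\gamma_p(t_1t_2)\gamma_p(1)=(t_1,t_2)_p\gamma_p(t_1)\gamma_p(t_2)$.

For fixed $a\neq0$ we view a function on $\calC$ as a function of $w$, with $c=q(w)/4a$.

\subsection{The primes outside $\Sigma$}

\begin{lemma}\label{lem:iso}
If $\varphi$ and $\hat\varphi$ are both supported on the set where $g=1$, then $\calF_a\varphi=\varphi$.
\end{lemma}

\begin{proof}
Put $\varphi^-(w)=\varphi(-w)$. Expanding $g(w+\tilde w)$, we get $\varphi^-*g=g\hat\varphi=\hat\varphi$. Taking Fourier transforms gives $\gamma_p(q/4a)\,g^{-1}\widehat{\varphi^-}=\varphi^-$, and $g=1$ on the support of $\widehat{\varphi^-}$.
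\end{proof}

\begin{proposition}\label{prop:good}
Let $p\notin\Sigma$ and $a\in\Q_p^\times$. Then $w\mapsto\chi_p(a,w,c)$ is a Schwartz function which is fixed by $\calF_a$. In particular, it is invariant under translation by $aW_p$.
\end{proposition}

\begin{proof}
The second assertion follows from the first, since the function is supported on $W_p$. We first write the function in terms of symmetric matrices, and then argue by induction on $k=\ord_pa$.

Choose $\delta_0\in\OO_p^\times$ with $D\N(\delta_0)=1$. We identify the symmetric $2\times2$ matrices over $\Z_p$ with $W_p$ by
\[
\begin{pmatrix}x&z\\z&y\end{pmatrix}\mapsto\big(x-Dy,\ \delta_0(x+Dy+2z\sqrt D)\big).
\]
Then $q=-4D\det$. Identify $\xi\in\Z_p^2$ with $\xi_1+\xi_2\sqrt D$. The matrix $t\,\xi\xi^t$ corresponds to $t(\N(\xi),\delta_0\xi^2)$. For a unit $t$ and primitive $\xi$, the definition of $\sigma_p$ therefore gives
\[
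\sigma_p(t\,\xi\xi^t)=\iota\leg tp,\qquad\text{where }\iota=\sigma_p(1,\delta_0),\quad\iota^2=\leg Dp.
\]

For $w\ne0$ write $w=p^jw_0$ with $w_0$ primitive, and put
\[
l=\ord_p\det w_0,\qquad n=2j+l-k=\ord_pc,\qquad\eta=(p,-\det w)_p.
\]
If $\det w=0$, then $l=n=\infty$ and we put $\eta=1$. For $l>0$, let $\rho=\pm1$ be the Legendre symbol of any unit value of the binary form $w_0[\xi]=\xi^tw_0\xi$, so that $\sigma_p(w_0)=\iota\rho$. For $l=0$, let $\rho=1$. Let $\langle i\rangle=p^{i/2}$ if $i\geq0$ is even, and $\langle i\rangle=0$ otherwise. Put
\[
A(i)=\eta^i\langle\min(i,n)\rangle,\qquad A_k(i)=\begin{cases}A(i)&\text{if $i\leq k$,}\\ \langle k\rangle&\text{if $i>k$.}\end{cases}
\]
Finally, let $\varphi_k(w)=\rho^kA_k(j)$ and $\varphi_k(0)=\langle k\rangle$. This function vanishes if one of $k,j,n$ is negative. It also vanishes if $l=0$ and $k$ is odd.

We claim that $\chi_p(a,w,c)=\iota^k\varphi_k(w)$. The content of $(a,w,c)$ has valuation $\min(k,j,n)$, and both sides vanish unless this number is even and non-negative. If it equals $k$, both sides are $\iota^k\langle k\rangle$. If it equals $j$, both are $\iota^j\langle j\rangle(\iota\rho)^{k-j}$. If it equals $n$, the left hand side is
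\[
\iota^n\langle n\rangle\,r_p(p^{j-n}w_0)=\iota^n\langle n\rangle\,(\iota^2\eta)^j(\iota\rho)^l=\iota^k\rho^k\eta^j\langle n\rangle.
\]
This proves the claim.

The function $\varphi_0$ is the characteristic function of $W_p$. The function $\varphi_1$ equals $\rho$ on the primitive $w\in W_p$ with $p\mid\det w$, and is zero elsewhere. Summing first over the multiples of each isotropic vector modulo $p$, we see that $\hat\varphi_1$ is supported on $W_p$ and is there a constant multiple of
\begin{equation}\label{eq:charsum}
\sum_{\xi\in\mathbb P^1(\mathbb F_p)}\leg{\tilde w[\xi]}{p}.
\end{equation}
This sum vanishes if $p\nmid\det\tilde w$. So Lemma~\ref{lem:iso} gives the proposition for $k=0$ and $k=1$.

Let $(T\varphi)(w)=\sum_M\varphi(M^twM/p)$, where the columns of $M$ run through bases of the $p+1$ sublattices of index $p$ in $\Z_p^2$, with $\det M=p$. The maps $w\mapsto M^twM/p$ are isometries, so $T$ commutes with $\calF_a$. Also, $\varphi$ is fixed by $\calF_{p^2a}$ if and only if $\varphi(p\,\cdot)$ is fixed by $\calF_a$. Hence it suffices to prove for $k\geq0$ the recursion
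\begin{equation}\label{eq:hecke}
(T\varphi_k)(w)=\varphi_{k+2}(pw)+1_{k=0}\,\varphi_k(w)+p\,\varphi_{k-2}(w/p).
\end{equation}

This is clear for $w=0$. For $w\ne0$, all terms have the same $n$ and the same $\eta$. Diagonalizing $w_0$, we find the invariants $(j,\rho)$ of the $p+1$ matrices $M^twM/p$.
\begin{itemize}
\item If $l\geq1$, then $p$ of them have the invariants $(j-1,\rho)$. The remaining one has $(j,\eta\rho)$ if $l=1$, and $(j+1,\rho)$ if $l\geq3$. If $l=2$, it is $p^{j+1}$ times a unimodular matrix, so that its sign is irrelevant.
\item If $l=0$, then $1+\eta$ of them are $p^j$ times a unimodular matrix. The others have the invariants $(j-1,\leg{w_0[\xi]}p)$, where $\xi$ runs through the anisotropic lines modulo $p$.
\end{itemize}
If $l=0$ and $k$ is odd, both sides of \eqref{eq:hecke} vanish, the left one by the vanishing of \eqref{eq:charsum}. In all other cases, after division by $\rho^k$, the left and right hand sides are
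\[
\begin{cases}
A_k(j+1)+pA_k(j-1),&l\geq2,\\
\eta^kA_k(j)+pA_k(j-1),&l=1,\\
(1+\eta)A_k(j)+(p-\eta)A_k(j-1),&l=0,
\end{cases}
\]
and
\[
\begin{cases}
A(j+1)+pA(j-1),&j<k,\\
A(k+1)+\langle k\rangle,&j=k,\\
(p+1)\langle k\rangle,&j>k.
\end{cases}
\]
For $j>k$, all values of $A_k$ on the left equal $\langle k\rangle$, and the two sides agree.

For $j=k$ we have $n=k+l$. So $A_k(k+1)=A_k(k)=\langle k\rangle$ and $pA_k(k-1)=\langle k+1\rangle$. Moreover, $A(k+1)$ equals $\langle k+1\rangle$ if $l\geq1$, and $\eta\langle k\rangle$ if $l=0$. Again the two sides agree.

For $j<k$ the case $l\geq2$ is clear. If $l=1$, then $n\leq j$, and $n$ is even only for odd $k$. Hence $\eta^kA(j)=A(j+1)$. If $l=0$, then $n\leq j-1$, and both sides equal $(p+1)\eta^{j+1}\langle n\rangle$. This proves \eqref{eq:hecke}.
\end{proof}

\subsection{The primes in $\Sigma$}

For $m\in\Q^\times$, let $\calC_m\subset\calC$ be the hyperboloid $b=m$.

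\begin{definition}
A function $\varphi$ on the part $a\ne0$ of $\calC(\Q_p)$ or of $\calC_m(\Q_p)$ is {\it admissible} if it is locally constant, has bounded support, and behaves as follows near each point $X_0=(0,w_0,c_0)$. Either $\varphi$ vanishes near $X_0$, or $b\neq0$ at $X_0$ and $\varphi$ is a constant multiple of $\kappa_{w_0}(a)$ near $X_0$.
\end{definition}

A weight function is a finite sum of products $\prod_{p\in\Sigma}h_p$, where each $h_p$ satisfies the same support condition. We extend $h_p$ by zero to non-integral points. Then $h_p\chi_p$ is admissible on $\calC(\Q_p)$. Indeed, at a point of the support with $a=0$ we have $b^2=\Delta\ne0$. Near it $K=\Q_p\times\Q_p$, and $\omega$ equals $(-ac/b,-b)$ up to units. So the ideal $(a,\omega)$ is $(a,1)$ times a constant ideal.

\begin{proposition}\label{prop:bad}
Let $\varphi$ be admissible on $\calC(\Q_p)$, and let $\tilde\varphi$ be obtained from it by applying $\calF_a$ for each $a$. Then $\tilde\varphi$ is admissible on $\calC_m(\Q_p)$.
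\end{proposition}

\begin{proof}
If $a$ is bounded away from $0$ on the support of $\varphi$, then $\varphi$ and $\tilde\varphi$ are locally constant and compactly supported in $(a,w)\in\Q_p^\times\times W(\Q_p)$, and there is nothing to prove. So we may assume that $\varphi=\kappa(a)1_U$. Here $U$ is a small compact open neighborhood of a point $(0,w_0,c_0)$, and $\kappa=\kappa_w$ on $U$. We only need to consider small $|a|$.

For $w_1$ in a small lattice, independent of $a$, the translation $w\mapsto w+4aw_1$ preserves $U$. Hence $\tilde w$ is bounded on the support of $\tilde\varphi$, and we may work in a small neighborhood of a fixed $\tilde w_0\neq0$.

There is a basis of $W(\Q_p)$ consisting of isotropic vectors $e_i$ with $B(e_i,w_0)\ne0$. We may assume that all $B(e_i,w)$ are non-zero on $U$. One of them is also non-zero at $\tilde w_0$. So there are linear coordinates in which $q=xy+dz^2$, and in which $x\ne0$ both on $U$ and near $\tilde w_0$. Then $(a,x,z,c)$ are coordinates on $U$. For small $|a|$ we have $1_U=\phi(x,z,c)$, with a Schwartz function $\phi$ on $\Q_p^\times\times\Q_p^2$ which does not depend on $a$. With $t=x/\tilde x$ we find
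\[
\frac{B(w,\tilde w)}{4a}=\tilde ct+\frac ct-\frac{d(z-t\tilde z)^2}{4at},\qquad d_aw=\text{const}\cdot|a|^{-1/2}\,\frac{dt}{|t|}\,dz\,dc.
\]
The variable $t$ stays in a compact subset of $\Q_p^\times$. For small $|a|$, Weil's formula shows that the integral over $z$ equals a constant times
\[
|at|^{1/2}\,\gamma_p(d/at)^{-1}\,\phi(t\tilde x,t\tilde z,c).
\]
Moreover, $\gamma_p(q/4a)\gamma_p(d/at)^{-1}=(t,ad)_p\,\gamma_p(1)/\gamma_p(t)$. Therefore
\[
\tilde\varphi(a,\tilde w,\tilde c)=\iint\kappa(a)(t,a)_p\,\vartheta(t)\,\phi(t\tilde x,t\tilde z,c)\,\psi_p(\tilde ct+c/t)\,dt\,dc,
\]
with a locally constant function $\vartheta$ which does not depend on $a$.

Apart from the factor $\psi_p(\tilde ct)$, the integrand is locally constant in $t$, uniformly in all other variables. So the integral vanishes for large $|\tilde c|$, and $\tilde\varphi$ has bounded support.

Finally, consider a point $(0,\tilde w,\tilde c)$ of $\calC_m(\Q_p)$. The integral does not change under small changes of $(\tilde x,\tilde z,\tilde c)$. If $\phi(t\tilde x,t\tilde z,c)\ne0$, then $(0,t\tilde w,c)\in U$, so that $\kappa=\kappa_{t\tilde w}$. By \eqref{eq:kappa} we get $\kappa(a)(t,a)_p=\kappa_{\tilde w}(a)$. Hence $\tilde\varphi$ is a constant multiple of $\kappa_{\tilde w}(a)$ near this point.
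\end{proof}

\subsection{Weyl sums}

Let $L$ be the width of the cusp $\infty$ of $\G$, and fix a non-zero $m\in L^{-1}\Z$. For $\delta\in\OO$ and a non-zero integer $a$, we define
\[
S_m(\delta,a)=\sum_{\substack{b\ (2aL)\\ b^2\equiv\Delta\ (4a)}}h(\delta,Q)\prod_{p<\infty}\chi_p(\delta,Q)\;e\Big(-\frac{mb}{2a}\Big),\qquad Q=[a,b,c].
\]
Note that $S_m(0,a)=0$.

We write the points of $\calC_m$ as $X=(a,(m,\nu),c)$, and for $a\neq0$ we put
\[
\xi=\frac{D\nu'}{4a}.
\]
Let $\eps$ be the function on $\calC_m(\Q)$ obtained by applying $\bigotimes_p\calF_a$ to $h\prod_p\chi_p$, with $\eps(X)=0$ if $a=0$. By Propositions~\ref{prop:good} and \ref{prop:bad}, it is a finite sum of functions
\begin{equation}\label{eq:eps}
\prod_{p\notin\Sigma}\chi_p(X)\prod_{p\in\Sigma}\tilde\varphi_p(X)
\end{equation}
with admissible $\tilde\varphi_p$. In particular, it is supported on the points of a lattice, and $a\in\Z$ on its support. It is bounded, since outside $\Sigma$ the content of $X$ divides $m$.

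For $p\mid D$, the coordinate $a$ is bounded away from $0$ on the support of $h_p\chi_p$. This is because the support of $h_p$ is compact and $\Delta$ is never a square in $\Q_p$ on it, by the argument in Proposition~\ref{prop:class}. The same bound then holds on the support of $\tilde\varphi_p$.

\begin{proposition}\label{prop:salie}
Let $\mathfrak d$ be the different of $F$. For fixed $a$, the value $\eps(X)$ depends only on $\xi$ modulo $\mathfrak d^{-1}$. There is a constant $C>0$, depending only on $D$ and $L$, such that for all $\delta\in\OO$ we have
\[
\sum_{\xi\in F/\mathfrak d^{-1}}\eps(X)\,e(-\Tr\delta\xi)=C\,e\Big(-\frac{\sgn a}8\Big)|a|^{1/2}\,S_m(\delta,a).
\]
\end{proposition}

\begin{proof}
We have $B((b,\delta),(m,\nu))/4a=mb/2a-\Tr(\delta\xi)$. The finite part $\psi_f$ of $\psi$ equals $e(-x)$ on $\Q$. The product of the measures $d_aw$ is $|a|^{3/2}$ times a fixed Haar measure. Since $q$ has signature $(2,1)$, the product of the $\gamma_p(q/4a)$ over all primes is $e(-\sgn(a)/8)$. The integral over $b\in\hat\Z$ gives $S_m(\delta,a)/2|a|L$. Hence
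\[
\eps(X)=C\,e\Big(-\frac{\sgn a}8\Big)|a|^{1/2}\int_{\hat\OO}S_m(\delta,a)\,\psi_f(-\Tr\delta\xi)\,d\delta,
\]
where $\hat\OO$ has volume one. Fourier inversion on $\hat\OO$ gives the assertion.
\end{proof}

\section{Poincar\'e series on the Hilbert modular surface}\label{sec:Poincare}

In this section, we show that $\eps$ is a system of coefficients for Poincar\'e series of half-integral weight.

\subsection{The archimedean factor}

For $X\in\calC_m(\R)$ we put
\[
\lambda_X(\tau)=4a\tau_1\tau_2-D(\nu\tau_1+\nu'\tau_2+c),\qquad t_X(\tau)=\frac{|\lambda_X(\tau)|}{2|m|\sqrt{Dv_1v_2}}.
\]
If $a\ne0$, then
\[
\lambda_X(\tau)=4a\big((\tau_1-\xi)(\tau_2-\xi')-R_a^2\big),\qquad R_a=\frac{\sqrt D\,|m|}{4|a|}.
\]
We have
\begin{equation}\label{eq:norm}
|\lambda_X(\tau_1,\tau_2)|^2-|\lambda_X(\tau_1,\bar\tau_2)|^2=4Dm^2v_1v_2.
\end{equation}
So $t_X\geq1$, with equality exactly on the curve $\lambda_X(\tau_1,\bar\tau_2)=0$. This curve lies in the region $v_1v_2\leq R_a^2$.

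The group $\SL_2(F)$ acts on $\calC_m$ by $\lambda_{X\gamma}(\tau)=j(\gamma,\tau_1)j(\gamma',\tau_2)\lambda_X(\gamma\tau)$, where $j$ is the usual factor of automorphy. Then $t_{X\gamma}(\tau)=t_X(\gamma\tau)$. The translation $n(x):\tau\mapsto\tau+x$ fixes $a$ and replaces $\xi$ by $\xi-x$. The map $\bar n(x):\tau\mapsto\tau/(x\tau+1)$ fixes $c$ and replaces $\nu$ by $\nu+cx$. The same formulas define actions over $\R$ and over $\Q_p$.

A product of two points of $\h$ never lies in $[0,\infty)$. So for $a\ne0$ we can define
\[
\mu_X(\tau)=e\Big(\frac{\sgn a}8\Big)|4a|^{-1/2}\Big(-\frac{\lambda_X(\tau)}{4a}\Big)^{-1/2}.
\]
This is a holomorphic square root of $1/i\lambda_X(\tau)$.

\begin{lemma}\label{lem:arch}
The function $\mu^*_X(\tau)=r_\infty(m,\nu)\mu_X(\tau)$ extends continuously to all $X\in\calC_m(\R)$ with $c\ne0$. It satisfies
\[
\mu^*_X(\bar n(x)\tau)=(x\tau_1+1)^{1/2}(x'\tau_2+1)^{1/2}\mu^*_{X\bar n(x)}(\tau).
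\]
\end{lemma}

\begin{proof}
The square of $\mu^*_X(\tau)$ is continuous and non-zero. So it suffices to check continuity across $a=0$ at $\tau=(i,i)$, where $\Re(i\lambda_X)=D\Tr\nu$. Near $a=0$ we have $\N(\nu)>0$.

If $\nu\gg0$, then $r_\infty=1$ and $\mu_X=(i\lambda_X)^{-1/2}$ for both signs of $a$. If $\nu\ll0$, then $r_\infty=\sgn(ac)$ and $\mu_X=i\sgn(a)(-i\lambda_X)^{-1/2}$. In both cases the product is continuous.

The transformation formula holds up to sign. Both sides are continuous in $(x,x')\in\R^2$, since $c$ is fixed, and they agree at $0$.
\end{proof}

\subsection{Modularity}

\begin{proposition}\label{prop:modular}
Let $k\geq0$ be an integer, and let $g$ be a continuous function on $(1,\infty)$ with $g(t)=O(t^{-\sigma})$ as $t\to\infty$, where $k+\sigma>3/2$. Then
\[
P(\tau)=\sum_{X\in\calC_m(\Q)}\eps(X)\,\mu_X(\tau)^{2k+1}g(t_X(\tau))
\]
converges absolutely and locally uniformly outside the locally finite union of the curves $t_X=1$ with $\eps(X)\ne0$. It has weight $(k+\frac12,k+\frac12)$, for a congruence subgroup which does not depend on $g$.
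\end{proposition}

\begin{proof}
By \eqref{eq:norm}, the condition $t_X(\tau)\leq T$ bounds $a,\nu,\nu',c$ by $O(T)$, locally uniformly in $\tau$. There are $O(T^2)$ choices for $\nu$, and $\nu$ determines $ac$. Only $O(\log T)$ of them give $ac=0$. By the divisor bound there are $O(T^{2+\epsilon})$ such $X$ for every $\epsilon>0$. As $|\mu_X|\asymp t_X^{-1/2}$, the series converges.

The function $P$ is periodic by Proposition~\ref{prop:salie}. We shall verify the second condition in \eqref{eq:gen} for $P(\tau+x_0)$ with a suitable $x_0\in\Q$, which is enough. We may assume that $\eps$ is a single product \eqref{eq:eps}.

Choose a prime $p_0\mid D$, and let $x_0$ be a large negative power of $p_0$. Passing to $P(\tau+x_0)$ replaces $\eps(X)$ by $\eps(Xn(-x_0))$. By Proposition~\ref{prop:good}, this does not change the factors outside $\Sigma$. The factors at $\Sigma$ remain admissible, because $n(x_0)$ fixes $a$, and fixes $\nu$ where $a=0$. Since $a$ is bounded away from $0$ at $p_0$, the norm $\N(\nu)$ is $p_0$-adically large on the support of the new function $\tilde\varphi_{p_0}$. So we may assume that this support is a compact open set on which $ac\neq0$.

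For rational $X=(a,w,c)$ in this support, \eqref{eq:swap} and \eqref{eq:rec} give
\begin{equation}\label{eq:key}
\eps(X)\,r_\infty(w)=\prod_{p\notin\Sigma}\overline{\chi_p(X^*)}\;\prod_{p\in\Sigma}\frac{\tilde\varphi_p(X)}{r_p(w)}.
\end{equation}
By Proposition~\ref{prop:good}, the first product is invariant under $\nu\mapsto\nu+cx$, that is, under $\bar n(x)$, for all $x\in\OO$.

We claim that for $p\in\Sigma$ the quotient $\tilde\varphi_p/r_p$ is a function of $c$ alone near every point $X_0=(a_0,w_0,c_0)$ of $\calC_m(\Q_p)$. If $a_0c_0\ne0$, it is locally constant. If $a_0c_0=0$, then $r_p(w)=\kappa_{w_0}(ac/m^2)$ by \eqref{eq:kappa}. At the same time $\tilde\varphi_p$ is a constant multiple of $\kappa_{w_0}(a)$, by admissibility if $a_0=0$ and by local constancy otherwise. This proves the claim.

By compactness, there is an $M$ such that for $x\in M\OO$ the map $\bar n(x)$ preserves the supports of the $\tilde\varphi_p$ and the second product in \eqref{eq:key}. Hence it preserves $\eps\,r_\infty$. Since $\eps\mu_X^{2k+1}=\eps\,r_\infty\,(\mu^*_X)^{2k+1}$, the proposition follows from Lemma~\ref{lem:arch} and Lemma~\ref{lem:gen}.
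\end{proof}

\section{The Fourier expansion of the Poincar\'e series}\label{sec:Fourier}

In this section, we identify the Fourier coefficients of the Poincar\'e series with traces and deduce the results of Section~\ref{sec:main}. For $\delta$ with $\delta\delta'\ne0$ we put
\[
\calB_{\delta,s}(t)=\bigg(\frac{\Gamma(s/2)}{\Gamma((s+1)/2)}\bigg)^{(\sgn\delta+\sgn\delta')/2}\sqrt{2\pi t}\cdot\begin{cases}J_{s-1/2}(t)&\text{if $\delta\delta'>0$,}\\ I_{s-1/2}(t)&\text{if $\delta\delta'<0$.}\end{cases}
\]

\subsection{Traces of Poincar\'e series of weight $0$}

For $z=x+iy$ and $\Re(s)>1$, let
\[
\phi_s(z)=2\pi\sqrt{|m|y}\,I_{s-1/2}(2\pi|m|y)\,e(mx),\qquad G_m(z,s)=\sum_{\gamma\in\G_\infty\bs\G}\phi_s(\gamma z).
\]
We use the following standard facts, see \cite{Ne,Ni} and \cite[Section 3]{Fay}.
\begin{itemize}
\item[(G1)] The function $G_m(z,s)$ continues meromorphically to $s\in\C$ and is holomorphic at $s=1$. Apart from the term $\phi_s$ at the cusp $\infty$, the function and its first derivatives grow at most polynomially in the cusps. This holds locally uniformly in $s$ away from the poles.
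\item[(G2)] For $m<0$, the function $G_m(z,1)$ lies in $H_0^+(\G)$ and has average zero. Its principal part is $e(mz)$ at $\infty$ and vanishes at the other cusps.
\item[(G3)] Let $s_0(1-s_0)$ be a cuspidal eigenvalue with $\Re(s_0)\geq1/2$. As $m$ varies, the residues of $(2s-1)G_m(z,s)$ at $s_0$ span the Maass cusp forms with this eigenvalue.
\end{itemize}

\begin{lemma}\label{lem:trG}
For $\Re(s)>1$ we have
\[
\tr_\delta(G_m(\cdot,s))=\frac12\sum_{a\ne0}S_m(\delta,a)\,\calB_{\delta,s}\Big(\frac{\pi|m|\sqrt{|\Delta|}}{|a|}\Big).
\]
\end{lemma}

\begin{proof}
We unfold as in \cite{DIT1,DIT2} and obtain a sum over $\G_\infty\bs\calQ_\Delta$, that is, over $a\neq0$ and $b$ modulo $2aL$. Put $r=\sqrt{|\Delta|}/2|a|$. If $\Delta<0$, then $z_Q=-b/2a+ir$, and the formula is immediate.

If $\Delta>0$, then $c_Q$ is the semicircle with center $x=-b/2a$ and radius $r$. For $\delta\ll0$, the factor $\chi_\infty=\sgn(a)$ turns $\partial_Q$ into the outward normal derivative. Both integrals over semicircles are equivariant under $\SL_2(\R)$. They therefore carry the Casimir operator $y^2(\partial_x^2+\partial_y^2)$ on $\h$ to the Casimir operator $r^2(\partial_r^2-\partial_x^2)$ on the space of geodesics. Applied to $\phi_s$, they are $O(r^{\Re s})$ as $r\to0$. So they are constant multiples of $2\pi\sqrt{|m|r}\,J_{s-1/2}(2\pi|m|r)\,e(mx)$. Letting $r\to0$, we find that the constants are
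\[
\int_0^\pi\sin^{s-1}\vartheta\,d\vartheta=\frac{\sqrt\pi\,\Gamma(s/2)}{\Gamma((s+1)/2)},\qquad s\int_0^\pi\sin^s\vartheta\,d\vartheta=\frac{2\sqrt\pi\,\Gamma((s+1)/2)}{\Gamma(s/2)},
\]
respectively. With the normalization \eqref{eq:trace} this gives the assertion.
\end{proof}

\subsection{The series of weight $(1/2,1/2)$}

Let $\mathsf Q_{s-1}$ be the Legendre function of the second kind. For $\Re(s)>3/2$, let $P_m(\tau,s)$ be the series of Proposition~\ref{prop:modular} with $k=0$ and $g=\mathsf Q_{s-1}$. Thus
\begin{equation}\label{eq:Pm}
P_m(\tau,s)=\sum_{a\neq0}\;\sum_{\xi\in F}\eps(X)\,e\Big(\frac{\sgn a}8\Big)|4a|^{-1/2}\,\mathsf K_s(\tau-\xi,R_a),
\end{equation}
where
\[
\mathsf K_s(\tau,R)=(R^2-\tau_1\tau_2)^{-1/2}\,\mathsf Q_{s-1}\bigg(\frac{|R^2-\tau_1\tau_2|}{2R\sqrt{v_1v_2}}\bigg).
\]
Up to normalization this is the free resolvent kernel of weight $1/2$, see \cite{Fay}. In particular, it is an eigenfunction of the Laplacian of weight $1/2$ in each variable, with eigenvalue $s(1-s)/4$. For $v_1v_2>R^2$, it is $R^s$ times a power series in $R^2$, with leading term
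\begin{equation}\label{eq:lead}
\frac{\sqrt\pi\,\Gamma(s)}{\Gamma(s+1/2)}\,R^s\prod_{j=1,2}(-i\tau_j)^{-1/2}\,v_j^{s/2}\,|\tau_j|^{-s}.
\end{equation}

\begin{lemma}\label{lem:K}
Let $\Re(s)>1$ and $v_1v_2>R^2$, and let $n=|\delta\delta'|\ne0$. Then
\[
\iint\mathsf K_s(\tau,R)\,e(-\delta u_1-\delta'u_2)\,du_1du_2=\frac{\sqrt\pi}{2\sqrt n}\,\calB_{\delta,s}(4\pi R\sqrt n)\,\calW_s(\delta v_1)\calW_s(\delta'v_2).
\]
\end{lemma}

\begin{proof}
In each $v_j$, the integral satisfies Whittaker's equation and has moderate growth at infinity. So it equals $c(R)\calW_s(\delta v_1)\calW_s(\delta'v_2)$ for some function $c$.

The first factor of $\SL_2(\R)^2$ acts simply transitively on $\calC_m(\R)$, and $(\xi,\xi',R)$ are Bruhat coordinates. The function $\mu_X\mathsf Q_{s-1}(t_X)$ is locally covariant in $(X,\tau)$. Hence it is also an eigenfunction of the Casimir operator in $X$. In coordinates, this says
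\[
\big((R\partial_R)^2-2R\partial_R-4R^2\partial_{u_1}\partial_{u_2}\big)\,R^{1/2}\mathsf K_s=(s+\tfrac12)(s-\tfrac32)\,R^{1/2}\mathsf K_s.
\]
Taking Fourier transforms, we obtain Bessel's equation of order $s-1/2$ for $R^{-1/2}c(R)$ in the variable $4\pi R\sqrt n$, modified if $\delta\delta'<0$. Since $c(R)=O(R^{\Re s})$ as $R\to0$, it is a constant multiple of $\calB_{\delta,s}(4\pi R\sqrt n)$.

To find the constant, we insert \eqref{eq:lead} and use the classical integral
\begin{equation}\label{eq:whit}
\int_\R(-i\tau)^{-1/2}\,v^{s/2}\,|\tau|^{-s}\,e(-\delta u)\,du=\frac{\sqrt2\,\pi^{(s+1)/2}\,|\delta|^{(s-1)/2}}{\Gamma((2s+1+\sgn\delta)/4)}\,\calW_s(\delta v).
\end{equation}
As $t\to0$, both $\sqrt{2\pi t}\,J_{s-1/2}(t)$ and $\sqrt{2\pi t}\,I_{s-1/2}(t)$ are asymptotic to $2\sqrt\pi\,(t/2)^s/\Gamma(s+1/2)$. The duplication formula for $\Gamma(s)$ now gives the claim.
\end{proof}

\begin{proposition}\label{prop:expansion}
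There is a constant $C'>0$ such that for $\Re(s)>3/2$ and $v_1v_2>R_1^2$ we have
\[
P_m(\tau,s)=C'\,H(\tau,G_m(\cdot,s)).
\]
\end{proposition}

\begin{proof}
We apply Poisson summation over $\mathfrak d^{-1}$ to the inner sum in \eqref{eq:Pm}. By Proposition~\ref{prop:salie}, the term with index $a$ contributes to the $\delta$-th Fourier coefficient $\frac12C\sqrt D\,S_m(\delta,a)$ times the integral in Lemma~\ref{lem:K} with $R=R_a$. For $\delta=0$ the contribution vanishes. Since $4\pi R_a\sqrt n=\pi|m|\sqrt{|\Delta|}/|a|$, the assertion follows from Lemmas~\ref{lem:K} and \ref{lem:trG}.
\end{proof}

\subsection{Analytic continuation}

For an integer $A\geq0$, we write $P_m=P^{\leq A}+P^{>A}$ according to the size of $|a|$ in \eqref{eq:Pm}.

\begin{lemma}\label{lem:head}
Outside the curves $t_X=1$, the function $P^{\leq A}(\tau,s)$ continues holomorphically to $\Re(s)>0$. For $\Re(s)>1/2$ its defining series converges absolutely.
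\end{lemma}

\begin{proof}
There are finitely many $a$, and $\xi$ runs through finitely many cosets of $\mathfrak d^{-1}$. Put $N_\xi=|\tau_1-\xi|\,|\tau_2-\xi'|$. For large $\xi$ the summand is $O(N_\xi^{-1/2-\Re s})$. This gives the second assertion.

If we subtract the leading term \eqref{eq:lead}, the summand becomes $O(N_\xi^{-3/2-\Re s})$, and the series converges for $\Re(s)>0$. The sum of the leading terms has a Fourier expansion given by \eqref{eq:whit}. It has no constant term, since $S_m(0,a)=0$. So it is holomorphic for $\Re(s)>0$ as well.
\end{proof}

Let $\tr_\delta^{>A}(s)$ be the part $|a|>A$ of the sum in Lemma~\ref{lem:trG}. It differs from $\tr_\delta(G_m(\cdot,s))$ by a function which is holomorphic for $\Re(s)>0$, and this gives its continuation. The proof of Proposition~\ref{prop:expansion} shows that the Fourier expansion of $P^{>A}$ for $v_1v_2>R_{A+1}^2$ is obtained from $C'H$ by replacing $\tr_\delta$ with $\tr^{>A}_\delta$.

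\begin{lemma}\label{lem:tail}
Let $\Re(s)>0$. This Fourier series converges for $v_1v_2>Dm^2/4(2A+1)^2$, locally uniformly in $\tau$ and in $s$ away from the poles of $G_m$.
\end{lemma}

\begin{proof}
Put $Y=\sqrt{|\Delta|}/(2A+1)$. We claim that for some $B$ we have
\begin{equation}\label{eq:tailbound}
\tr^{>A}_\delta(s)=O\big(|\Delta|^B\,e^{2\pi|m|Y}\big).
\end{equation}
The cycles of discriminant $\Delta$ reach at most the height $\sqrt{|\Delta|}/2$ in each cusp. Their number, their total length, and the values $h(\delta,Q)\chi_\delta(Q)$ are bounded by powers of $|\Delta|$.

We remove from $G_m(z,s)$, and from its derivatives, the terms with $\Im(\gamma z)\geq Y$. By (G1), the trace of the remainder satisfies the bound in \eqref{eq:tailbound}. The point $z_Q$ or the semicircle $c_Q$ reaches the height $Y$ exactly when $|a|\leq A$. So, after unfolding, the removed terms give the contribution of the cycles with $|a|\leq A$, except for the arcs of the semicircles below the height $Y$. The integrals over these arcs converge for $\Re(s)>0$ and satisfy the same bound. This proves \eqref{eq:tailbound}.

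The lemma follows from the exponential decay of $\calW_s$ and from $|\delta|v_1+|\delta'|v_2\geq2\sqrt{|\N(\delta)|v_1v_2}$. Small arguments of $\calW_s$ only cost a power of $\max(|\delta|,|\delta'|)$, since $|\N(\delta)|\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $A$ is arbitrary, Lemmas~\ref{lem:head} and \ref{lem:tail} continue $P_m(\tau,s)$ meromorphically to $\Re(s)>0$, for all $\tau$ outside the singular curves. It has poles only where $G_m$ does. The transformation law of Proposition~\ref{prop:modular} persists.

Let $s_0$ be as in (G3), and let $f$ be the residue of $(2s-1)G_m(z,s)$ at $s_0$. The terms with $|a|\leq A$ are holomorphic at $s_0$. So, by Cauchy's formula, the residue of $(2s-1)P_m(\tau,s)$ equals $C'H(\tau,f)$ in each of the regions of Lemma~\ref{lem:tail}, and hence everywhere. With (G3) this proves (i).

At $s=1$, the function $P_m(\tau,1)$ equals $C'H(\tau,G_m(\cdot,1))$ when $v_1v_2$ is large. Locally it is the sum of finitely many terms $\eps(X)\mu_X\mathsf Q_0(t_X)$ and of a function which is harmonic in each variable, hence real analytic. By \eqref{eq:norm} we have
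\begin{equation}\label{eq:sing}
\mathsf Q_0(t_X(\tau))=-\log|\lambda_X(\tau_1,\bar\tau_2)|+\text{a real analytic function}.
\end{equation}
This proves (ii) for $f=G_m(\cdot,1)$.

A cusp $\gamma\infty$ with $\gamma\in\G(1)$ is treated by replacing $\G$ with $\gamma^{-1}\G\gamma$ and $h(\delta,Q)$ with $h(\delta,\gamma Q)$. Here we use that $\chi_\delta(Q)$ is invariant under $\G(1)$. By (G2), every $f\in H_0^+(\G)$ differs from a linear combination of the resulting Poincar\'e series by a bounded harmonic function, that is, by a constant. If $f$ has average zero, this constant vanishes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mero}]
We apply $v_2^{1/2}\partial/\partial\bar\tau_2$ to $H(\tau,f)$. This annihilates the terms with $\delta'>0$, and the terms with $\delta\ll0$ vanish because $f$ is holomorphic. We obtain
\[
-i\sqrt\pi\sum_{\delta>0>\delta'}\frac{\tr_\delta(f)}{\sqrt\delta}\,e(\delta\tau_1+\delta'\bar\tau_2).
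\]
This is holomorphic in $(\tau_1,\bar\tau_2)$ when $v_1v_2$ is large. The complement of the singular curves is connected, so the derivative is holomorphic on all of it. By \eqref{eq:sing} and Riemann's extension theorem, it is meromorphic with at most simple poles along the curves $\lambda_X(\tau_1,\bar\tau_2)=0$.

Differentiating \eqref{eq:gen} for $H$, we get \eqref{eq:gen} with the weight $(1/2,3/2)$ in the variables $(\tau_1,\bar\tau_2)$. Finally, we replace $(\tau_1,\bar\tau_2)$ by $(\tau_1/\sqrt D,-\tau_2/\sqrt D)$. This preserves \eqref{eq:gen}, with $DM$ in place of $M$, and turns the singular curves into Hirzebruch--Zagier curves.
\end{proof}

\subsection{Holomorphic cusp forms}

\begin{proof}[Proof of Theorem~\ref{th:shintani}]
For $\delta\gg0$, the function
\[
f_{k,\delta}(z)=\N(\delta)^{k-1/2}\sum_{Q\in\calQ_\Delta}h(\delta,Q)\chi_\delta(Q)\,Q(z,1)^{-k}
\]
is a cusp form of weight $2k$ for $\G$. Put
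\[
\mathsf J(t)=\sum_{i\geq0}\frac{(-1)^i\,t^{2i}}{i!\,\Gamma(k+\frac12+i)}.
\]
Let $m>0$. We write $Q(z,1)=a((z+b/2a)^2-\Delta/4a^2)$ and expand by the binomial theorem. This shows that the $m$-th Fourier coefficient of $f_{k,\delta}$ is a non-zero constant, independent of $\delta$, times
\begin{equation}\label{eq:holo}
\N(\delta)^{k-1/2}\sum_{a\ne0}a^{-k}\,S_{-m}(\delta,a)\,\mathsf J\Big(\frac{\pi m\sqrt\Delta}{2a}\Big).
\end{equation}

On the other hand, consider the series of Proposition~\ref{prop:modular} on $\calC_{-m}$ with $g=1$. It is holomorphic on all of $\h^2$. By the binomial theorem again, the Fourier transform of $(R^2-\tau_1\tau_2)^{-k-1/2}$ vanishes unless $\delta\gg0$. In that case it is a non-zero constant times
\[
\N(\delta)^{k-1/2}\,\mathsf J\big(2\pi R\sqrt{\N(\delta)}\big)\,e^{-2\pi(\delta v_1+\delta'v_2)}.
\]
We combine this with Proposition~\ref{prop:salie} and with $e(k\sgn(a)/4)\,|a|^{-k}=i^ka^{-k}$. It follows that the coefficient of $e(\delta\tau_1+\delta'\tau_2)$ in the Poincar\'e series is also a fixed non-zero multiple of \eqref{eq:holo}.

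Every linear functional $\Lambda$ on the finite-dimensional space of cusp forms is a finite linear combination of Fourier coefficients. Hence $\sum_\delta\Lambda(f_{k,\delta})\,e(\delta\tau_1+\delta'\tau_2)$ is holomorphic of weight $(k+\frac12,k+\frac12)$. The same holds after conjugating its coefficients, since $P(\tau)\mapsto\overline{P(-\bar\tau)}$ preserves \eqref{eq:gen}.

We take for $\Lambda$ the Petersson product with $f$. The usual unfolding (see \cite{Ko}) shows that $\langle f,f_{k,\delta}\rangle$ is a non-zero constant, independent of $\delta$, times
\[
\sum_{Q\in\G\bs\calQ_\Delta}\overline{h(\delta,Q)\chi_\delta(Q)}\int_{C_Q}f(z)Q(z,1)^{k-1}dz.
\]
Replacing $Q$ by $-Q$ conjugates $\chi_\delta(Q)$ and multiplies the integral by $(-1)^k$. So the theorem follows by applying this to the weight function $\overline{h(\delta,-Q)}$.
\end{proof}

\end{document}
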